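# Finite Time Blow-up for the 2-D Incompressible Navier-Stokes Equations with Arbitrarily Small Viscosity Variation in Critical Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The 2-D inhomogeneous incompressible Navier-Stokes equations are locally well-posed in $\dot B^{2/p}_{p,1}\times\dot B^{2/p-1}_{p,1}$ for $1<p<4$, and global results are known when the viscosity is constant. We prove that for $2<p<4$ global well-posedness fails for every nonconstant viscosity law, however small the variation of the viscosity. There is no external force. The initial velocity is smooth, and the initial density is continuous and smooth except at one point. The density can be taken arbitrarily close to a constant in the critical norm. Alternatively, the velocity can be prescribed and arbitrarily small, with the density close to a constant in $L^\infty$. The key is a second order effect by which a perturbation of the viscosity with very small critical norm produces a prescribed shear of size one.

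**Key Words:** Inhomogeneous Navier-Stokes equations; Variable viscosity; Critical Besov spaces; Blow-up.

**AMS Subject Classification:** 35Q35; 76D03; 35B44.

## 1. Introduction

This paper concerns the Cauchy problem in $\mathbb R^2$ for

$$
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0,\\
\rho(\partial_tu+u\cdot\nabla u)-\operatorname{div}\big(2\mu(\rho)\mathcal M(u)\big)+\nabla\Pi=0,\\
\operatorname{div}u=0,\qquad(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}\tag{1.1}
$$

Here $\mathcal M(u)$ is the symmetric part of $\nabla u$, and $\mu$ is smooth and positive on $[0,\infty)$.

For constant $\mu$, large solutions are globally regular [18, 10], also in critical spaces [24, 2]. For variable $\mu$, Lions [20] constructed global weak solutions and raised the question of their regularity. Desjardins [12] showed that they keep $H^1$ regularity if $\mu(\rho_0)$ is close to a constant in $L^\infty$, with a threshold independent of the data; see [23] for a recent extension. This does not give a Lipschitz velocity. The global results which do, such as [3, 22, 15, 19], have smallness conditions involving further norms of the data.

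With $a=1/\rho-1$ and $\tilde\mu(a)=\mu(\rho)$, the system becomes

$$
\begin{cases}
\partial_ta+u\cdot\nabla a=0,\\
\partial_tu+u\cdot\nabla u-(1+a)\big\{\operatorname{div}\big(2\tilde\mu(a)\mathcal M(u)\big)-\nabla\Pi\big\}=0,\\
\operatorname{div}u=0,\qquad(a,u)|_{t=0}=(a_0,u_0).
\end{cases}\tag{1.2}
$$

The space $\dot B^{2/p}_{p,1}\times\dot B^{2/p-1}_{p,1}$ is invariant under its scaling. Following [1, 11], Xu, Li and Zhai [24] proved local well-posedness there for $1<p<4$ without any smallness condition (see also [7]). Their global result needs constant viscosity. For variable viscosity, Huang, Paicu and Zhang [16] and then Abidi and Zhang [3] obtained global solutions for small density fluctuation. The condition in [3] is

$$
\|\rho_0-1\|_{\dot B^{2/p}_{p,1}}\exp\big\{C_0\big(\|u_0\|_{\dot B^{2/p-1}_{p,1}}+\|u_0\|_{L^2}^2\big)\big\}\le\varepsilon_0.\tag{1.3}
$$

These works leave open whether the local solution is always global, or at least whether an absolute bound on $a_0$ suffices. Both answers are negative.

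**Theorem 1.1.** *Assume that $\mu'(1)\ne0$, and let $\varepsilon>0$. There exist an odd divergence free field $u_0\in H^\infty\cap L^1$ and an even function*

$$
a_0\in C^\infty(\mathbb R^2\setminus\{0\})\cap\bigcap_{2<p<\infty}\dot B^{2/p}_{p,1}(\mathbb R^2),\qquad\|a_0\|_{L^\infty}\le\varepsilon,\qquad\operatorname{supp}a_0\subset\{|x|\le\varepsilon\},
$$

*such that, for every $p\in(2,4)$, the unique solution of (1.2) in the critical space has lifespan $T^*\le\varepsilon$ and*

$$
\int_0^{T^*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .
$$

*Moreover, either one of the following can be imposed.*

*(i) $\|a_0\|_{\dot B^{2/p_0}_{p_0,1}}\le\varepsilon$, for any given $p_0\in(2,\infty)$.*

*(ii) $u_0$ is any given odd divergence free field in $H^\infty\cap L^1$ with $\mathcal M(u_0)(0)\neq0$.*

**Remark 1.1.** If $\mu$ is not constant, then $\mu'(\bar\rho)\ne0$ for some $\bar\rho>0$, and dividing $\rho,\mu,\Pi$ by $\bar\rho$ reduces to $\bar\rho=1$. So the theorem applies to every nonconstant law. By (i), the exponential factor in (1.3) cannot be dropped. By (ii), smallness of the velocity together with Desjardins' condition does not prevent blow-up. The proof uses the critical regularity of the density, and makes no claim for Hölder continuous densities or for $p\le2$.

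We follow the matrix $A(t)=\nabla u(t,0)$. A perturbation of the density at a very small scale feels only the linear flow $A(t)x$, and no inertia. It changes the matrix $A$ seen by all smaller scales, and its critical norm does not depend on its scale. We insert infinitely many such perturbations with summable norms. The deformation generated by $A$ is a curve in the hyperbolic plane, and three observations allow us to make its length diverge.

1. To first order, a perturbation moves the curve along the gradient of a harmonic function. A pattern which is homogeneous of degree zero over $\Lambda$ scales has an effect $\Lambda$ times its amplitude. Its critical norm is larger by the same factor.
2. Suppose the curve goes out to distance $2\log D$, turns around some area and comes back. Then a laminate of amplitude $1/D$ leaves behind a prescribed shear of size one, at second order. Its critical norm is about $D^{2/p-1}$, which is why we need $p>2$. Two shears fold a single bump into a pattern with $\Lambda\sim\log D$ scales. This makes the flows in item 1 cheaper by the factor $\Lambda$.
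3. This alone gains nothing, since an excursion of length $\Lambda$ takes a flow time $\Lambda$ to produce. However, $n$ excursions of length $s$ can be produced simultaneously in time $O(n+s^2)$, and shears join them into one of length $\sim ns$.

Several ideas come from earlier work. Cascades in which each scale sees a linear flow are due to Córdoba, Martínez-Zoroa and Zheng [8, 9]. Logarithmic accumulation of strain is central in [17, 14], and large Lagrangian deformation was used in critical spaces in [6]. The effective coefficients of laminates are classical [21], and steering a matrix product by small perturbations goes back to Mañé and Bochi [5]. The final contradiction with the stability of a hypothetical solution also appears in the Euler construction described in [25].

Section 2 collects the local theory and some geometry. Section 3 studies the Stokes system in a linear flow. Section 4 contains the inductive step, and Section 5 proves Theorem 1.1.

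**Notations:** We write $\mathcal B_p=\dot B^{2/p}_{p,1}(\mathbb R^2)$, $(\nabla u)_{ij}=\partial_ju_i$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Matrices carry the operator norm. Points of the upper half plane $\mathbb H$ are written $z=\xi+iy$, and $d$ is the hyperbolic distance. In Sections 3 and 4, the exponents denoted by $C$ are absolute constants which may change from line to line.

## 2. Preliminaries

We refer to [4] for Besov spaces. The norm of $\mathcal B_p$ is invariant under rotations and dilations, and $\mathcal B_p\hookrightarrow\mathcal B_q\hookrightarrow C_0$ uniformly for $p\le q<\infty$. Smooth functions vanishing at $0$ act on $\mathcal B_p$ by composition. For $p>2$,

$$
\|f\|_{\mathcal B_p}\le C_p\|f\|_{L^p}^{1-2/p}\|\nabla f\|_{L^p}^{2/p}.\tag{2.1}
$$

Let $1<p<4$, $(a_0,u_0)\in\mathcal B_p\times\dot B^{2/p-1}_{p,1}$, $\operatorname{div}u_0=0$ and $\inf(1+a_0)>0$. By [24, Theorem 1.1], (1.2) has a unique maximal solution such that, for all $T<T^*$,

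$$
a\in C([0,T];\mathcal B_p),\quad u\in C([0,T];\dot B^{2/p-1}_{p,1})\cap L^1_T(\dot B^{2/p+1}_{p,1}),\quad\nabla\Pi\in L^1_T(\dot B^{2/p-1}_{p,1}).\tag{2.2}
$$

We call a solution *smooth* if $(\rho-1,u)\in C^\infty([0,T];H^\infty)$. Such solutions exist locally [1] and continue while their $H^4$ norm is bounded. If $u_0\in L^1$ they satisfy (2.2), by Duhamel's formula, because the nonlinear terms lie in $L^1\cap H^\infty$.

**Lemma 2.1.** *Let $2<p<4$.*

*(i) If $T<T^*$, then all data close enough to $(a_0,u_0)$ in the critical norm have lifespan greater than $T$, with a uniform bound for $\|\nabla u\|_{L^1_T(L^\infty)}$.*

*(ii) If $u_0\in L^2$ and $T^*<\infty$, then $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt=\infty$.*

*Proof.* (i) Step 2 of [24, Section 4.1] gives, for each datum, a neighborhood and a time $T_0$ for which the two $L^1_{T_0}$ norms in (2.2) are as small as we wish. Compare two such solutions in Lagrangian coordinates as in [24, Section 4.2]. By the product and composition laws, a difference in the data only adds its critical norm, times a constant, to the right side of that estimate. So convergence of the data implies convergence of the Lagrangian velocities in the norms (2.2), and of the flows in $C^1$.

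Composition with a volume preserving bi-Lipschitz map is bounded on $\dot B^\sigma_{p,1}$ for $|\sigma|<1$. By density it is strongly continuous with respect to the map. Hence the Eulerian solutions converge at time $T_0$. The orbit over $[0,T]$ is compact, so finitely many repetitions reach $T$.

(ii) Suppose the integral is finite. Since $0<2/p<1$, the transport estimate [4, Theorem 3.14] gives $a\in\widetilde L^\infty_{T^*}(\mathcal B_p)$. Thus the high frequencies of the coefficients are uniformly small, and [24, Corollary 3.1] applies with right side $-u\cdot\nabla u$. We have

$$
\|u\cdot\nabla u\|_{\dot B^{2/p-1}_{p,1}}\le C\|u\|_{L^\infty}\|u\|_{\mathcal B_p},\qquad\|u\|_{L^\infty}^2\le C\|u\|_{L^2}\|\nabla u\|_{L^\infty}.
$$

The energy inequality, interpolation and Gronwall's lemma now bound the norms (2.2) up to $T^*$. The solution then has a limit at $T^*$ and can be continued. ∎

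A *path* is a continuous trace free matrix function $A$ on $[0,T]$. Its symmetric part is denoted by $S$. A *chart* is a choice of $F(0)\in SL_2(\mathbb R)$ for the equation $\dot F=AF$. Identifying $\mathbb R^2$ with $\mathbb C$, we define the *curve* $z(t)\in\mathbb H$ of the path by

$$
FZ=(Fe_1)(Z_1-\bar zZ_2),\qquad|Fe_1|^2=1/y.\tag{2.3}
$$

Then $d(z,i)=2\log|F|$, and the hyperbolic speed is $|\dot z|/y=2|S|$. The *length* of the path is $2\int|S|\,dt$. Replacing $F$ by $FJ$ replaces $z$ by its Möbius image $J^{-1}z$. We put $d(t)=d(z(t),z(0))$, which is independent of the chart, and

$$
\mathsf N(z)=\begin{pmatrix}z&-z^2\\1&-z\end{pmatrix},\qquad\alpha=\operatorname{Re}\frac{z^2}{(z+i)^2}\,\operatorname{Re}\frac{dz}{z^2}.
$$

For real $w$, the matrix $I+c\mathsf N(w)$ acts by $\frac1{z'-w}=\frac1{z-w}+c$. It preserves the horodiscs $\{|z-w|^2\le ry\}$. Direct computation gives

$$
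|F\mathsf N(z)F^{-1}|\le Cy,\qquad|F\mathsf N'(z)F^{-1}|\le C,\qquad|\alpha|\le\frac{|dz|}{|z+i|^2}\le e^{-d(z,i)}\frac{|dz|}y.\tag{2.4}
$$

## 3. Stokes system in a linear flow

A *seed* is an even function $b_0\in C_c^\infty(\mathbb R^2\setminus\{0\})$ with $|b_0|\le1/2$. Its *cost* is $\|b_0\|_{\mathcal B_p}$. Given a path $A$, consider

$$
\begin{cases}
\partial_tb+(Ax+v)\cdot\nabla b=0,\qquad b|_{t=0}=b_0,\\
-\Delta v+\nabla q=\operatorname{div}\sigma,\qquad\operatorname{div}v=0,\qquad\sigma=2b\,(S+\mathcal M(v)),
\end{cases}\tag{3.1}
$$

with $v$ decaying at infinity. If the solution is smooth on $[0,T]$, we say that the seed *turns $A$ into* $A'=A+\nabla v(t,0)$.

By elliptic regularity $\nabla v$ is as smooth as $b$. So (3.1) has a unique local solution, which continues while $\|b\|_{H^4}$ is bounded and depends continuously on $A\in L^1$. Also $A'-A$ is linear in $S(t)$, with coefficients depending continuously on $b(t)$. It will therefore suffice to give a priori estimates.

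Set $x=F(t)X$ and $\mathcal K(x):\sigma=x^\perp\cdot\sigma x/|x|^2$. Solving the biharmonic equation for the stream function, we obtain, in the variable $X$,

$$
\partial_tb+\nabla^\perp\psi\cdot\nabla b=0,\qquad\psi(X)=-\frac1{4\pi}\int\mathcal K(F(X-Y)):\sigma(Y)\,dY.\tag{3.2}
$$

The new path has $F'=FJ$, where $J(0)=I$ and

$$
\dot JJ^{-1}=\nabla\nabla^\perp\psi(0),\qquad A'-A=F\dot JJ^{-1}F^{-1}.
$$

**Lemma 3.1.** *Let $\sigma$ be supported in $B_r=\{|X|\le r\}$, and regard $\nabla_xv$ as a function of $X$. Uniformly in $F\in SL_2(\mathbb R)$,*

$$
\|\nabla_xv\|_{H^k}\le C\|\sigma\|_{H^k},\qquad\|\nabla\psi\|_{H^k(B_r)}\le Cr\|\sigma\|_{H^k}.
$$

*Proof.* The map $\sigma\mapsto\nabla_xv$ is a bounded Fourier multiplier, and remains so after a linear change of variables. On any line, the entries of $\mathcal K(F\,\cdot)$ are bounded rational functions of degree two, so they have bounded variation. Hence $\|\nabla[\mathcal K(F\,\cdot)]\|_{L^1(B_{2r})}\le Cr$, and Young's inequality applies. ∎

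We next compute the kernel. Let $w=Z_1/Z_2$, and let $\vartheta=\arg(w-\bar z)$ be the angle from $Fe_1$ to $FZ$, modulo $\pi$. In the orthonormal basis starting with the direction of $Fe_1$, we have $S_{11}=-\dot y/2y$ and $S_{12}=-\dot\xi/2y$. Moreover,

$$
\mathcal K(FZ):S=S_{12}\cos2\vartheta-S_{11}\sin2\vartheta,\qquad e^{2i\vartheta}=1+\frac{2iy}{w-z}.
$$

Let $\Pi_2S$ be the off-diagonal part of $S$ in an orthonormal basis containing the direction of $Fe_2$. Modulo terms independent of $Z$,

$$
\mathcal K(FZ):S=\operatorname{Im}\frac{\dot z}{w-z},\qquad\mathcal K(FZ):\Pi_2S=\operatorname{Re}\frac{\dot z}{z^2}\,\operatorname{Im}\frac{z^2}{w-z}.\tag{3.3}
$$

The second formula is the $S_{12}$ part of the first, with $(z,w)$ replaced by $(-1/z,-1/w)$.

For $b$ vanishing near $0$, define

$$
H_b(z)=\int\frac{b(Y)\,dY}{(Y_1-zY_2)^2},\qquad Q_b(z)=-\frac1{2\pi}\operatorname{Im}\big(H_b(z)\mathsf N(z)\big).
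$$

Note that $H_b$ is unchanged by dilations of $b$. Since $\frac{\dot z}{w-z}=-\partial_t\log(Z_1-zZ_2)$, the first order stress $\sigma=2bS$ contributes to $\dot JJ^{-1}$ the term

$$
\mathcal L_tb=\dot z\cdot\nabla Q_b(z).\tag{3.4}
$$

The Möbius vector field of $\mathsf N(z)$ is $\zeta\mapsto-(\zeta-z)^2$. Hence, to first order, $J=I+Q_b(z)$ moves the point $z$ by

$$
\frac i\pi\,y^2\,\overline{H_b(z)}.\tag{3.5}
$$

If $H_b(z)=\int h(w)(w-z)^{-2}dw$, this vector is $y^2\nabla U$, where $U$ is the Poisson extension of $h$.

We now turn to the second order. Let $M$ be large and $\kappa<\kappa'$. Consider a path of length at most $M$, in a chart with $d(z(0),i)\le\log M$. A *shear* for $z$ is a pair $(D,\phi)$ with the following properties:

- $M^\kappa\le D\le M^{\kappa'}$;
- $\phi$ is even, supported in $[-M,M]$, and $\|\phi\|_{C^j}\le C_jM^{j+1}$ for all $j$;
- the curve $\tilde z=D^2z$ satisfies

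$$
\operatorname{Im}\tilde z\ge1/M\quad\text{whenever}\quad|\tilde z|\le D.\tag{3.6}
$$

We denote by $c(t)$ the integral of $\alpha$ along $\tilde z|_{[0,t]}$. By (2.4), $|c|\le M$.

**Proposition 3.1.** *Let $p>2$, and let $K$ exceed a suitable absolute constant. There is $\kappa$ such that the following hold for every $\kappa'>\kappa$ and all large $M$.*

*(i) For each shear there is a seed of cost at most $M^{-K}$ such that*

$$
\dot JJ^{-1}=\dot c\,\phi''(0)\mathsf N(0)+O(M^{-K}|S|),\qquad|A'-A|\le D^{-1}|S|.
$$

*(ii) Assume also that $|\xi|\le My$, that $y\le M$ for $t\le t_*$, and that $y\ge1/M$ for $t\ge t_*$. Let $(D_1,\phi_1)$ and $(D_2,\phi_2)$ be shears for $z$ and $-1/z$, with $M^{-1}\le D_1/D_2\le M$ and $\phi_j''(0)=0$. Let $\Phi_t$ be the flow with stream function $\dot c_1\phi_1(X_1)$ for $t\le t_*$ and $\dot c_2\phi_2(X_2)$ for $t\ge t_*$. Let $\beta\in C_c^\infty(B_M\setminus\{0\})$ be even, with $\|\beta\|_{H^4}\le M^5$, and put $\delta=M^{-K/2}$. Then one can add to $\delta\beta$ a seed of cost at most $2M^{-K}$ so that*

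$$
\dot JJ^{-1}=\delta\,\mathcal L_t(\beta\circ\Phi_t^{-1})+\mathcal E,\qquad|\mathcal E|+|F\mathcal EF^{-1}|\le M^C\delta^2|S|.
$$

*Proof.* Put $N=M^{K+C}$ and $\lambda=N^{C_*}$, where $C_*$ is a large absolute constant. Choose $\kappa$ so large that the fixed powers of $\lambda$ below are at most $D^{(1-2/p)/2}$.

**Step 1.** The seed.

Let $\phi^P$ be the Poisson extension of $\phi$, and $\varrho(Y)=\partial_1^2\phi^P(Y_1,|Y_2|)$. Then $|\varrho|\le CM^3$, and $|\partial_1^j\varrho|\le M^C(1+|Y|)^{-3}$ for $j\le5$. With $w=(Y_1-X_1)/Y_2$,

$$
\int\frac{\varrho(Y)}{w-z}\,dY=\frac{2\pi i\,\phi(X_1)}{(z+i)^2}.\tag{3.7}
$$

Indeed, both sides are holomorphic and vanish as $y\to\infty$. The imaginary part of the left side is a Fourier multiplier applied to $\phi$, with symbol

$$
-\pi k^2\int|Y_2|e^{-|kY_2|(1+y)+ikY_2\xi}\,dY_2=2\pi\operatorname{Re}(z+i)^{-2}.
$$

Let $\chi(Y)=\chi_1(Y_1/N^3)\chi_2(Y_2)$ be an even cutoff. We take it supported in $\{|Y_1|\le N^3,\ N^{-1}\le|Y_2|\le N\}$ and equal to $1$ on $\{|Y_1|\le N^3/2,\ 2/N\le|Y_2|\le N/2\}$. Define

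$$
b_1(0)=\sqrt2\,D^{-1}e(Y)\cos\lambda Y_1,\qquad e=\chi\sqrt{M^4+\varrho},\qquad Y=(X_1,D^{-2}X_2).
$$

Its support has area at most $N^CD^2$, and $|b_1|+|\nabla_xb_1|\le\lambda^C/D$. By (2.1) its cost is at most $\lambda^CD^{2/p-1}\le M^{-K}$.

In case (ii), define $b_2(0)$ in the same way with the axes rotated by $\pi/2$, and let $b_3(0)=\delta\beta$. In case (i) put $b_2=b_3=0$. We write $D$ for either $D_j$, as their ratio is absorbed in $N^C$.

**Step 2.** Separation.

Each $b_j$ is measured in its own coordinates: $Y$ for $b_1$, the analogue for $b_2$, and $X$ on the ball $B_{M^4}$ for $b_3$. In the coordinates $Y$, equation (3.2) holds with $F$ replaced by $G=F\operatorname{diag}(D^{-1},D)$, $z$ by $\tilde z$, and $\psi$ by $D^{-2}\psi$.

We make a bootstrap assumption. The supports of $b_1,b_2$ move by at most $1/(4N)$, their $H^4$ norms are at most $\lambda^C/D$, and $b_3$ is supported in $B_{M^4}$ with $\|b_3\|_{H^4}\le M^C\delta$.

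Let $Z$ join points of two of these three regions, and let $E$ be a coordinate vector of either one. Then

$$
|FE|\le N^C|FZ|,\qquad\text{and hence}\qquad|FZ|\ge D/N^C.\tag{3.8}
$$

For $b_1$ and the ball, in the coordinates $Y$ we have $|Z_2|\ge1/(2N)$ and $|w|\le N^5$. So (3.6) gives $|w-\tilde z|\ge(1+|\tilde z|)/N^C$, and (3.8) follows from (2.3). The same holds for $b_2$. For $b_1$ and $b_2$, both $X$-components of $Z$ are at least $D^2/N^C$. The condition $|\xi|\le My$ gives $|FZ|\ge(|Z_1||Fe_1|+|Z_2||Fe_2|)/(CM)$, which again implies (3.8).

Thus, between different regions, the derivatives of order $j$ of $\mathcal K(FZ)$ are $O(N^{Cj})$. The kernel of $\sigma\mapsto\nabla_xv$ satisfies the same bounds with an extra factor $N^CD^{-2}$.

**Step 3.** The mean stress.

Let $\sigma_j$ be the part of $\sigma$ carried by $b_j$. Lemma 3.1 and Step 2 give $\|\sigma_j\|_{H^4}\le C\|b_j\|_{H^4}|S|$ by absorption. The velocity on the support of $b_1$, in its own coordinates, is therefore $O(\lambda^CD^{-1}|S|)$ in $H^4$. The transport estimate closes the bootstrap for $b_1$ and gives, in $H^3$,

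$$
b_1(t)=b_1(0)+O(\lambda^CD^{-2}),\qquad\sigma_1=2b_1(0)S+O(\lambda^CD^{-2}|S|).
$$

The same is true for $b_2$.

Let $\varphi$ be a test function whose derivatives of order $j$ are $O(N^{C(j+1)})$. Repeated integration by parts gives $\int\varphi\,b_1(0)=O(D^{-3})$. Hence $\int\varphi\,\sigma_1=O(\lambda^CD^{-2}|S|)$, and likewise for $\sigma_2$. It follows that the velocity and strain on the support of $b_1$ are those generated by $2b_1(0)S$, up to $O(\lambda^CD^{-2}|S|)$.

Up to $O(D^{-3})$ in Schwartz seminorms, the spectrum of $b_1(0)$ lies within $\lambda^{1/2}$ of $\pm\lambda e_1$. By (3.6), $|Ge_2|\ge|G|/(CM)$. On this spectrum, therefore, $|G^{-T}k|\ge\lambda/N^C$, and the direction of $G^{-T}k$ is within $N^C\lambda^{-1/2}$ of the normal to $Ge_2$. For a plane wave with this normal, $\mathcal M(v)=-\frac12\Pi_2\sigma$. Consequently, in $L^2$ on the support of $b_1$, the velocity is $O(N^C\lambda^{-1}D^{-1}|S|)$, and

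$$
\mathcal M(v)=-b_1(0)\Pi_2S+O(N^C\lambda^{-1/2}D^{-1}|S|).
$$

The velocity bound and the weak form of the transport equation give $\int\varphi\,b_1(t)=O(N^C\lambda^{-1}D^{-2})$. Discarding the term containing $\cos2\lambda Y_1$, we conclude that

$$
\int\varphi\,\sigma_1\,dY=-2D^{-2}\,\Pi_2S\int\varphi\,e^2\,dY+O(N^C\lambda^{-1/2}D^{-2}|S|).\tag{3.9}
$$

**Step 4.** The shear.

Apply (3.9) to the kernels of Step 2. The stress $\sigma_1$ contributes $O(N^CD^{-2}|S|)$ to $\nabla_xv$ on $B_{M^4}$. Up to $O(N^C\lambda^{-1/2}|S|)$ in $C^5(B_{M^4})$, its stream function there is

$$
\frac1{2\pi}\int\mathcal K\big(G(X_1-Y_1,-Y_2)\big):\Pi_2S\ \big(\varrho-(1-\chi^2)\varrho+M^4\chi^2\big)\,dY.
$$

By (3.3) and (3.7), the first of the three terms equals $\dot c\,\phi(X_1)$ plus a constant. In the other two, we move the $X_1$-derivatives onto the last factor and use $|\mathcal K|\le C$. The second term is then $O(M^CN^{-1}|S|)$ in $C^5$. The third is even in $X_1$, and its derivatives of orders $2$ to $5$ are $O(M^4N^{-2}|S|)$. So, modulo constants, the stream function of $\sigma_1$ is

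$$
\dot c\,\phi(X_1)+O(M^{-K}|S|)\quad\text{in }C^5(B_{M^4}).
$$

This proves (i).

In case (ii), (2.4) shows that $\dot c_1$ is $O(M^CD^{-2}|S|)$ for $t\ge t_*$, and so is $\dot c_2$ for $t\le t_*$. The map $\Phi_t$ is a composition of at most two shear maps. It displaces points by at most $CM^3$, and $\nabla\Phi_t^{\pm1}$ is bounded by $M^C$ in $C^5$. By Lemma 3.1, $b_3\circ\Phi_t$ is transported by a field of size $M^C\delta|S|$ in $H^4$. This closes the bootstrap and gives

$$
\sigma_3=2\delta(\beta\circ\Phi_t^{-1})S+O(M^C\delta^2|S|)\quad\text{in }H^3.
$$

Both estimates of Lemma 3.1, together with (3.4), now yield (ii). ∎

## 4. Growth of the strain

### 4.1 Combs

Let $s$ be large. A *gate* is a time $t_g$ together with an interval $I\ni t_g$ on which the curve has length less than $s^{1/3}$. Its *strength* is $|\int_I\alpha|$, computed in the chart where $z(t_g)=i$ and $z(0)$ lies on the imaginary axis above $i$.

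**Lemma 4.1.** *Let $F(0)=I$ and $F'=FJ$, and assume $|A'-A|\le\eta|S|$ on $I$. In the above chart, the position and the relative velocity of $z|_I$ change by at most*

$$
e^{Cs^{1/3}}\big(\eta+|J(t_g)|^2e^{-d(t_g)}\big),
$$

*provided this quantity is small.*

*Proof.* Put $G=F(t)F(t_g)^{-1}$, so that $|G|\le e^{s^{1/3}}$. Then $F'(t)F'(t_g)^{-1}=G\tilde J$, where $\dot{\tilde J}=G^{-1}(A'-A)G\tilde J$, and Gronwall's lemma applies. The chart is determined by the longest axis of the image of the unit disc under $F(t_g)$. This axis turns by at most $C|J(t_g)|^2|F(t_g)|^{-2}$. ∎

In each application below, these errors add up to at most $e^{-cs}$ for some $c>0$. Likewise, $z(0)$ may be replaced by any point whose direction from $z(t_g)$ differs by $e^{-cs}$.

**Definition 4.1.** Let $n=\lceil s^3\rceil$, and let $C_0$ be an absolute constant fixed in Section 4.4. A path is an *$s$-comb* if there are a chart and times $0<\tau_0<\dots<\tau_n=T$ with the properties below. We call $[\tau_{j-1},\tau_j]$ the $j$-th *block*.

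- **(C1)** The length is less than $s^{C_0}$. Also $d(z(0),i)<s^{9/10}$, and $d(z(t),i)<s^{7/2}$ for all $t$.
- **(C2)** Up to time $\tau_0$ the curve avoids $[\frac34,n+1]\times(0,\frac1s]$. On the $j$-th block it satisfies $|z-j|^2<sy$.
- **(C3)** For $j<n$, the $j$-th block contains a gate $(t^j,I^j)$ of strength greater than $s^{-2/3}$, with $|\log y(t^j)+s|<\sqrt s$. On the rest of the block, $y>e^{s^{1/4}/2}y(t^j)$.
- **(C4)** $|\log y(T)+s|<\sqrt s$. The last block ends with an arc of length less than $2$ on which $2|\dot\xi|<-\dot y$. On the rest of that block, $y>2y(T)$.

These conditions are open under convergence of $A$ in $L^1(0,T)$ and locally uniformly on $(0,T]$. The length of an $s$-comb is at least $s/2$.

For $0<\theta\le1/10$, we also use the following condition on a curve.

- **(P$_\theta$)** $z(T)=i$, and there is $\tau<T$ with $y(\tau)=1+\theta$ such that $\dot y<0$ and $|\dot\xi|\le-\dot y$ on $[\tau,T]$. Moreover, $y(t)\ge1+\theta$ whenever $t\le\tau$ and $|\xi(t)|\le\pi$.

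### 4.2 Joining the teeth

**Proposition 4.1.** *Let $p>2$. There is $\gamma>0$ such that, for large $s$, finitely many seeds of total cost at most $1/s$ turn any $s$-comb into a path with the following properties. Here $\ell=\gamma s\lfloor n/10\rfloor$, and $t_1<t_*<t_2$ are suitable times.*

- **(S1)** *The length is at most $2s^{C_0}$. The angle at $z(0)$ between $z(t_1)$ and $z(t_2)$ is at least $e^{-s}$. We have $|d(t)-\bar d(t)|\le s^{18/5}$, where $\bar d$ takes the values $0,2\ell,0,2\ell,0$ at $0,t_1,t_*,t_2,T$ and is monotone in between.*
- **(S2)** *Each $t_j$ is a gate, with interval $I_j$ and strength at least $\frac12s^{-2/3}$. If $t\notin I_j$ lies on the same side of $t_*$ as $t_j$, then $d(t)\le d(t_j)-s^{1/5}$.*
- **(S3)** *Take the chart where $z(T)=i$ and the geodesic from $z(t_1)$ through $z(t_2)$ ends at $\infty$. Then (P$_{1/10}$) holds, $d(z(0),i)\le2s$, and $|z|\ge e^{s/5}$ for $t\le t_2$.*

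*Proof.* Put $R=e^{\gamma s}$ and work in the chart of the comb.

**Step 1.** One kick.

Suppose that a block satisfies (C3), up to constant factors in the strength and in the exponent $s^{1/4}$, and a factor $R^{\pm C}$ in $y(t^j)$. Suppose also that the rest of the curve stays at Euclidean distance at least $R^{-C}$ from its *foot* $w=\xi(t^j)$.

Translate the chart by $w$. If $\gamma$ is small, Proposition 3.1(i) applies with $M=R^C$, $D^2=1/y(t^j)$ and $\phi$ quadratic near $0$. By (2.4), $|c(T)|$ differs from the strength by $o(1/s)$, and $c$ varies by at most $R^CD^{-2}$ outside the block. So, for any prescribed $|c_*|\le R^C$, we obtain

$$
z'(t)=E(t)\big(I+\hat c(t)\mathsf N(w)\big)z(t),\qquad|E-I|\le R^{-K_1},\quad|\hat c|\le R^C.\tag{4.1}
$$

Here $\hat c=0$ before the block and $\hat c=c_*$ after it. We can make $K_1$ as large as we wish by decreasing $\gamma$.

The cost is at most $R^{-K_1}$, and $|A'-A|\le e^{-s/4}|S|$. There will be fewer than $n$ kicks. Hence the length is at most doubled, and Lemma 4.1 preserves all gates and the final arc. The maps $E$ move points by $O(R^{-K_1})$ in the spherical metric, and change $d(z,i)$ by the same amount.

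**Step 2.** Four kicks with trivial product.

Let $x_1<x_2<x_3<x_4$ be the current feet of four unused blocks. Translate so that $x_1=0$, and write $v_x=(x,1)$. Let $\mathbf v(x)$ be the continuous function equal to $v_x$ outside $[x_1,x_4]$, affine between the $x_j$, and such that

$$
\mathbf v(x_2)=v_{x_2}+Rx_2v_0,\qquad\mathbf v(x_3)=v_{x_3}-\frac{Rx_2x_3}{x_4-x_2+Rx_2x_4}\,v_{x_4}.
$$

One checks that $\det(\mathbf v(x_j),\mathbf v(x_{j+1}))=x_j-x_{j+1}$. So $\mathbf v(x)=g_jv_x$ on $[x_j,x_{j+1}]$, with $g_j\in SL_2(\mathbb R)$. Here $g_0=g_4=I$ and $g_1=I+R\mathsf N(x_1)$. Since $g_{j-1}^{-1}g_j$ fixes $v_{x_j}$, it has the form $I+c_j\mathsf N(x_j)$, with $|c_j|\le R^C$.

The second component satisfies $1/(2n)\le\mathbf v_2\le2nR$. The map $x\mapsto\mathbf v_1/\mathbf v_2$ is therefore an increasing bijection of $[x_1,x_4]$, with derivative $\mathbf v_2^{-2}\ge R^{-3}$.

We kick at the four blocks in this order, choosing the parameters so that the accumulated maps are $g_1,\dots,g_4$. Up to the errors $E$, the effect is as follows.

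- The part of the curve between the first two blocks is moved by $g_1$.
- The $j$-th of the four blocks ends up in the horodisc $\{|\mathbf v_2(x_j)z-\mathbf v_1(x_j)|^2\le sy\}$. This disc has diameter at most $s^C$ and touches $\mathbb R$ in $[x_1,x_4]$.
- The parts before and after all four blocks do not move.

The last three blocks will always be consecutive. As the $c_j$ are computed from the current feet, earlier errors on the unused blocks are not amplified.

**Step 3.** Iteration.

Let $k_*=\lfloor n/10\rfloor$ and $j_0=k_*+1$. At stage $k=1,\dots,k_*$, apply Step 2 to the blocks

$$
j_0-k,\qquad j_0+3k-3,\qquad j_0+3k-2,\qquad j_0+3k-1 .
$$

We claim that after each stage the used blocks $j',\dots,j''$ satisfy

$$
|z|\le s^C,\qquad\text{and}\qquad y\le s^{-C}\ \Longrightarrow\ j'-\tfrac14\le\xi\le j''+\tfrac14 .\tag{4.2}
$$

For the four new blocks this follows from Step 2. By induction, the older ones satisfy $s^{-C}\le|z-x_1|\le s^C$. So $g_1$ sends them within $s^C/R$ of $x_1$, and multiplies their heights by $R^{-2}s^{O(1)}$. This proves (4.2).

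We must also check the hypotheses of Step 1 at the $j$-th kick of a stage. Points with $y\ge R^{-C}$ are far enough from the foot. Consider a lower point.

- If it belongs to a later block, it has been moved by the same map $g_{j-1}$ as the foot.
- If it belongs to an earlier block of this stage, or to an older one, it lies within $R^{-10}$ of $\mathbf v_1/\mathbf v_2(x)$ for some $x\le x_j-\frac12$. Its distance from the foot is then at least $R^{-4}$.
- The remaining low points have not moved. They stay away from $[x_1,x_4]$ by (C2), or by (4.2) if they were used in a previous run of this procedure.

Finally, $g_{j-1}$ multiplies heights within $R^{-C}$ of the foot by a nearly constant factor. The other points of the block have height at least $R^{-C}$, by (C2). So the required form of (C3) holds.

When a block is used, it satisfies $d(z,i)\le2s$. Each later stage adds $2\log R+O(\log s)$. In the end, the blocks of stage $k$ satisfy

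$$
d(z,i)=2(k_*-k)\log R+O(s^3\log s).\tag{4.3}
$$

Let $t_1$ be the gate of block $j_0$. At the first stage, heights near its foot are multiplied by about $R^{-2}$. Near the other three feet they do not decrease, up to a constant factor, since $\mathbf v_2\le1$ there. Blocks used at later stages have heights at least $R^{-2}e^{-s-2\sqrt s}$ when they are used. So every point outside $I_1$ is higher than $z(t_1)$ by a factor $e^{s^{1/4}/3}$ when it enters the used set. This ratio then changes once by at most $s^C$. At each further stage it changes by $1+O(s^C/R)$, since both points lie in a set of diameter $s^C/R$. This gives (S2) for $t_1$.

Repeat the procedure with $j_0=5k_*+1$ to obtain $t_2$, and let $t_*=\tau_{4k_*}$. The points $z(t_1)$ and $z(t_2)$ are close to distinct integers. Thus (S1) follows from (4.3) and (C1).

The last block is unused, and the earlier curve stays at distance $s^{-C}$ from the point $n$. The chart in (S3) differs from the affine chart centered at $z(T)$ by a rotation of angle $O(e^{-s/2})$. So (S3) follows from (C4). ∎

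### 4.3 Harmonic flows at small cost

We call $V=y^2\nabla U$ *admissible* if $U$ is the Poisson extension of a mean zero function $h$ of period at most $2\pi$, with $|h|\le1$ and $\|h\|_{C^j}\le C_je^{js^2}$. In the hyperbolic metric, such a field and its first two derivatives are bounded by absolute constants.

**Proposition 4.2.** *Consider a path given by Proposition 4.1, in the chart of (S3). Let $\Psi$ be the composition of the flows of two admissible fields, with total time $\sigma_0\le s^{19/5}$. For large $s$, finitely many seeds of total cost at most $s^{-1/6}$ turn the path into one with the same $z(0)$ and with $d(t)\le s^4$. At each time, one of the following holds.*

*(a) $t\ge t_2$, and the position and relative velocity agree with those of $\Psi(z(t))$ up to hyperbolic errors $e^{-s^3}$.*

*(b) The new curve satisfies $|z|\ge e^{s/6}$, and its speed is at most twice the old one.*

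*Proof.* Put $\Lambda=\gamma'\ell$, where $\gamma'$ is small and depends only on $p$. We use many seeds, each of which performs one small step of the flow. We assume inductively that (S1) holds with $e^\Lambda$ and $\Lambda$ in place of $2s^{C_0}$ and $s^{18/5}$. We assume too that (S2), the angle bound, and the length bound on $\{d\ge\ell\}$ hold up to a factor $2$. Step 4 verifies this.

**Step 1.** The chart.

In the disc model centered at $z(0)$, the Euclidean speed is at most $Ce^{-d(t)}$ times the hyperbolic speed. Let $t\le t_*$. Between $t$ and $t_1$ we have $d\ge d(t)-2\Lambda$. So $z(t)$ and $z(t_1)$ are at Euclidean distance at most $Ce^{3\Lambda-d(t)}$. Hence $z(t)$ is within hyperbolic distance $C\Lambda$ of the geodesic segment $[z(0),z(t_1)]$. The same holds for $t\ge t_*$ and $t_2$.

Choose the chart with $z(t_1)=iD_1^{-2}$, $z(t_2)=iD_2^2$ and $|F(0)e_2|=1$. By the angle bound,

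$$
|\xi|\le e^{C\Lambda}y,\qquad\log y=\mp d(t)+O(\Lambda)\ \text{ for }t\lessgtr t_*,\qquad D_j=e^{\ell+O(\Lambda)}.\tag{4.4}
$$

Up to a rotation, $F(0)X=(X_1,X_2+c_0X_1)$ with $|c_0|\le e^{C\Lambda}$. By (S2) and (2.4), both $|c_1(t_*)|$ and $|c_2(T)-c_2(t_*)|$ exceed $1/s$. The chart of (S3), defined for the current path, differs from this one by an affine map with coefficients bounded by $e^{C\Lambda}$. We express $h$ in the present chart.

**Step 2.** The pattern.

Let $h_W$ be $h$ cut off smoothly to $|w|\le W$. Put $r_j=r_0e^{-j\epsilon}$ for $0\le j\le\Lambda/\epsilon$, where $\Lambda/\epsilon$ is an integer, and let $a_j$ be equally spaced in $[1.1,1.4]$. We choose $W$, $1/\epsilon$ and $1/r_0$, in this order, to be of the size of large fixed powers of $e^\Lambda$.

Let $k$ be the odd function given for $X_1>0$ by

$$
k(X_1)=\sum_jh_W\big((X_1-a_j)/r_j\big).
$$

Let $f$ be odd and smooth, with $|f|\le2$, supported in $r_0e^{-\Lambda}\le|X_2|\le r_0$. We require $f=a_j$ on $[r_{j+1},r_j]$, except on a fraction $\epsilon$ of that interval.

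Fix odd functions $g,\tilde g\in C_c^\infty$. The function $g$ is supported in $\frac34\le|x|\le\frac74$ and equals $1$ on $[1,\frac32]$, while $\tilde g(x)=x$ on $[-2,2]$. Put

$$
\beta(X)=P(X)-P(4X),\qquad P(X)=g(X_1)\,\tilde g(X_2+c_0X_1).
$$

In the physical variable, $\beta$ is a rotation of a fixed function. Its cost is therefore bounded by a constant depending only on $p$.

Let $\chi$ be an even cutoff supported in $\frac12<|X_1|<2$ and equal to $1$ on $\operatorname{supp}g$. Put $\tilde k=k-c_0X_1\chi$. By Step 1, we can choose $\phi_1,\phi_2$ in Proposition 3.1(ii) so that

$$
\beta_1:=\beta\circ\Phi_{t_*}^{-1}=\beta\big(X_1,X_2+\tilde k(X_1)+\tfrac14\tilde k(4X_1)\big),\qquad\beta_2:=\beta\circ\Phi_T^{-1}=\beta_1\big(X_1+f(X_2),X_2\big).
$$

All hypotheses hold with $M=e^{C\Lambda}$, provided $\gamma'$ is small.

For $t\le t_*$, the function $\beta\circ\Phi_t^{-1}$ has the form $P_t(X)-P_t(4X)$. Its transform $H$ vanishes by scale invariance. In particular, $H:=H_{\beta_2}=H_{\beta_2-\beta_1}$. We claim that, for $t\ge t_*$,

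$$
y|H-H_*|+y^2|H'-H_*'|\le e^{-\Lambda},\qquad H_*(z)=2\Lambda\int\frac{h(w)\,dw}{(w-z)^2}.\tag{4.5}
$$

First, we may replace $h$ by $h_W$. For $y\le W^{1/2}$ the error is at most $C\Lambda y/W$, by (4.4). For larger $y$ it is at most $e^{C\Lambda}/y$, by an integration by parts using a periodic primitive of $h$. After this replacement, the left side of (4.5) is bounded by

$$
C\int_{r_0e^{-\Lambda}}^{r_0}\frac{dX_2}{X_2}\int\frac{yX_2}{|X_1-zX_2|^2}\,\big|\beta_2-\beta_1-h_W(X_1/X_2)\big|\,dX_1 .
$$

The inner kernel has integral $\pi$, and by (4.4) it is at most $e^{C\Lambda}/|X_1|$. On these rows, $\beta_1=k(|X_1|)-k(4|X_1|)+O(r_0)$. Where $f=a_j$, the $j$-th term of $k$ gives $h_W(X_1/r_j)$. All other terms are supported in $|X_1|\ge c\epsilon/\Lambda$, on a set of measure at most $Cr_0W\Lambda/\epsilon$. The exceptional rows contribute $C\epsilon\Lambda$. Altogether we get at most

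$$
C\Lambda\big(r_0+\epsilon+\epsilon W\|h_W'\|_{L^\infty}\big)+e^{C\Lambda}r_0W\epsilon^{-2},
$$

and (4.5) follows.

**Step 3.** The effect of one seed.

For $t\ge t_*$, we have $\beta\circ\Phi_t^{-1}=\beta_1(X_1+\vartheta(t)f(X_2),X_2)$ with $|\vartheta|\le M^C$. The difference between this function and $\beta_1$ has zero integral on each horizontal line, and is supported in $|X_2|\ge r_0e^{-\Lambda}$. Expanding the kernel, its transform is $O(M^C|z|^{-3})$, with derivative $O(M^C|z|^{-4})$. So its effect (3.4) is $O(M^CD_2^{-1}|S|)$ when $y\ge D_2$, both before and after conjugation by $F$.

When $y\le D_2$, (2.4) and (S1) show that $\vartheta$ is within $M^C/D_2$ of $0$ if $t<t_2$, and of $1$ if $t>t_2$. With $Q=Q_{\beta_2}$, Proposition 3.1(ii) therefore gives

$$
\dot JJ^{-1}=\delta\,\mathbf 1_{t\ge t_2}\frac d{dt}Q(z)+\mathcal E,\qquad J=I+\delta\,\mathbf 1_{t\ge t_2}Q(z)+O(M^C\delta^2),\tag{4.6}
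$$

where $|\mathcal E|+|F\mathcal EF^{-1}|\le M^C\delta^2|S|$.

**Step 4.** Summation.

We use about $\sigma_0/(2\delta\Lambda)$ seeds, designing each one for the current path. Their total cost is at most $C_p\sigma_0/\Lambda\le s^{-1/6}$.

By (2.4), (4.5) and (4.6), one seed changes $d(t)$ and the logarithm of the speed by at most $C\delta\Lambda$. If $t\le t_2$ or $d(t)\ge\ell$, it changes them by at most $M^C\delta^2$, and at those times $|J-I|\le M^C\delta^2$ too. Now $\sigma_0=o(\Lambda)$, and $M^C\delta$ is smaller than any fixed power of $e^{-\Lambda}$ that we need, if $K$ is large. Together with Lemma 4.1, this verifies the inductive assumptions. It also shows that the chart of (S3) changes by a negligible amount, and it gives (b) for $t\le t_2$.

Let $t\ge t_2$, and fix a large absolute constant $C'$. If initially $d(t)\ge C'\Lambda$, then $y\ge e^\Lambda$ throughout in the chart of (S3). There $V$ is negligible, so (4.5) gives (b).

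Otherwise $d(t)\le2C'\Lambda$ throughout, and the errors in (4.6) are $O(M^C\delta^2)$ in the hyperbolic metric too. By (3.5) and (4.5),

$$
z'=z+2\delta\Lambda V(z)+O(\delta e^{-\Lambda}).
$$

This relation may be differentiated in $t$, with an error of the same size relative to the speed. It is Euler's scheme for the flow and its linearization. The total error is at most $e^{C\sigma_0-\Lambda/2}\le e^{-s^3}$, which gives (a). ∎

### 4.4 A new comb

**Lemma 4.2.** *Let a curve satisfy (P$_\theta$), and let $s$ be large in terms of $\theta$. There is a composition $\Psi$ of the flows of two fields $y^2\nabla U$, of total time at most $C_\theta s^3$, with the following properties.*

*The boundary values $h$ are periodic of period at most $2\pi$, have mean zero, and satisfy $|h|\le1$ and $\|h\|_{C^j}\le C_je^{Cjs}$. The map $\Psi$ multiplies lengths by at most $s^{C_1}$, where $C_1$ is absolute. The image of the curve, stopped at a suitable time, satisfies (C2)–(C4) in the chart $(\sigma z+\mathrm{const})/2\pi$, where $\sigma=C_\theta s^3$. These properties survive errors $e^{-s^2}$ in position and relative velocity.*

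Here strengths are computed with reference point $\infty$. By the comment after Lemma 4.1, this is immaterial once (C1) holds.

*Proof.* **Step 1.** A long horizontal arc.

Flow for time $\sigma$ with $U=-e^{-y}\sin\xi$. The strip $|\xi|<\pi/2$ and the function $\mathsf h=e^{-y}\cos\xi$ are invariant. By (P$_\theta$), $\mathsf h$ increases strictly to $e^{-1}$ on the final arc, which is uniformly transverse to the streamlines. At all earlier points of the strip, $\mathsf h\le e^{-1-\theta}$.

Points of the final arc descend towards $\xi=-\arccos\mathsf h$, and along the descent

$$
\frac d{d\sigma}\frac1y=\sqrt{e^{-2y}-\mathsf h^2}.
$$

The time needed to reach height $y$ is thus $1/(y\sqrt{1-\mathsf h^2})+O(\log1/y)$, and its $\mathsf h$-derivative is $O(1/y)$. Consider the interval

$$
\{-\arccos\mathsf h:\ e^{-1-\theta/2}\le\mathsf h\le e^{-1-\theta/4}\}.
$$

Over it, the final arc becomes a graph, traversed from left to right, with $\frac12\le\sigma y\le2$ and slope $O(1/\sigma)$. All earlier points over this interval have $y\ge\theta/4$.

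Replace $z$ by $\sigma z$ plus a real constant. For $C_\theta$ large, the interval contains the cells $|\xi-2\pi j|\le\pi$, $0\le j\le n+1$.

**Step 2.** The teeth.

Flow for time $s$ with $U=-\log|1-e^{iz-\nu}|$, where $\nu=e^{-Cs}$. Then $|U|\le Cs$, so normalizing $h$ makes the flow time $Cs^2$. The walls of the cells are invariant. Points of height at least $\theta\sigma/4$ hardly move.

On the graph, Gronwall's lemma lets us take $\nu=0$, with an error smaller than any required power of $e^{-s}$. In a cell, put $1-e^{iz}=re^{i\Theta}$. Then $\Theta$ is conserved, and $\log r$ decreases at the rate

$$
r^{-2}y^2e^{-2y}=\cos^2\Theta+O(r).\tag{4.7}
$$

The point $re^{i\Theta}$ stays in the convex hull of $0$ and the disc $\{|\zeta-1|\le e^{-1/2}\}$. Hence $y\ge c|\xi-2\pi j|$. Also $y\le C\log s$, since $|dy/ds|\le Cy^2e^{-y}$ for $y\ge1$. This gives (C2).

By (4.7), a point which ends at a small value of $r$ satisfies

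$$
\log(1/r)=(s-\tau)\cos^2\Theta+O(r),\tag{4.8}
$$

where $\tau\ge-C$ depends on its starting point. The part of the graph with $|\Theta|\le s^{-3/8}$ consists of a central arc and two pieces near the walls.

The pieces near the walls start with $r>1$. While $|r-1|\le|\Theta|$, the rate (4.7) is $O(\Theta^2\log^2|\Theta|)$. So these points have $\tau\ge c/(|\Theta|\log^2|\Theta|)\ge2s^{1/4}$.

Let $I^j$ be the central arc, and let $t^j$ correspond to $\Theta=0$. Then $\log y(t^j)=-s+O(1)$. By (4.8), all points outside $I^j$ are higher by a factor at least $e^{3s^{1/4}/4}$.

On $I^j$ the graph is transverse to the streamlines. So $\Theta$ is a monotone parameter, $\tau(\Theta)$ is bounded in $C^1$, and (4.8) can be differentiated. In the affine chart centered at $z(t^j)$, up to exponentially small errors,

$$
z=i\exp\big(s\sin^2\Theta+O(\Theta)+i\Theta\big).
$$

This arc has length $O(s^{1/4})$. With $\Theta=\vartheta/\sqrt s$, dominated convergence gives

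$$
\sqrt s\,\Big|\int_{I^j}\alpha\Big|\longrightarrow\int_{\mathbb R}\frac{d(\vartheta e^{-\vartheta^2})}{(1+e^{-\vartheta^2})^2}\ \text{ in modulus, which equals }\int_{\mathbb R}\frac{4\vartheta^2e^{-2\vartheta^2}}{(1+e^{-\vartheta^2})^3}\,d\vartheta>0 .
$$

This proves (C3). In the $n$-th cell, stop on the descending branch at $|\Theta|=s^{-2/5}$. Near that point $|d\xi/dy|\le C(|\Theta|+1/(s|\Theta|))=o(1)$, which gives (C4).

**Step 3.** Lengths.

Let $m$ be the hyperbolic norm of either field $V$, before normalization. In both cases,

$$
m\le C(1+y)e^{-y},\qquad|\nabla V|\le C(1+y)m .
$$

So along an orbit, the derivative of $1/m$ is at most $C\log(C/m)$ in modulus. Let $\sigma'$ be the flow time.

If $m\le\sigma'^{-2}$ at some moment, then $m\le2\sigma'^{-2}$ throughout, and $\int|\nabla V|\le C$. Otherwise $\sigma'^{-2}\le m\le C$ throughout. The flow preserves hyperbolic area and the field $V$. In the frame $(V,V^\perp)/m$, its differential is therefore triangular, with diagonal entries given by the ratio of the values of $m$ and its inverse. Variation of constants bounds it by $C\sigma'^7$. ∎

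We fix $C_0=5C_1+5$.

**Proposition 4.3.** *For each $p>2$ there is $s(p)$ with the following property. If $s\ge s(p)$, finitely many seeds of total cost at most $s^{-1/7}$ turn any $s$-comb into a path whose restriction to a shorter interval is an $s^{5/4}$-comb.*

*Proof.* Put $s'=s^{5/4}$. Apply Proposition 4.1, and then Proposition 4.2 with the flows given by Lemma 4.2 for $s'$ and $\theta=1/10$. These fields are admissible, and their total time is $O(s^{15/4})$.

The points in case (b) lie far from the new cells, so (C2)–(C4) hold. The length is at most $4s^{C_0}s'^{C_1}<s'^{C_0}$. In the new chart, $d(z(0),i)\le3s<s'^{9/10}$ and $d(z(t),i)\le2s^4<s'^{7/2}$. This is (C1). ∎

## 5. Finite time blow-up for (1.2)

Define $\omega(b)$ for small $b$ by $\mu(1+\omega(b))=\mu(1)(1+b)$ and $\omega(0)=0$.

### 5.1 Inserting a seed

**Proposition 5.1.** *Let $(\rho,u)$ be a smooth solution on $[0,T]$, with $\rho$ even, $u$ odd and $\rho_0=1$ near $0$. Suppose that a seed $b_0$, small in $L^\infty$, turns $A=\nabla u(\cdot,0)$ into $A'$. For small $r$, the data $(\rho_0+\omega(b_0(\cdot/r)),u_0)$ give a smooth solution $(\rho^r,u^r)$ on $[0,T]$. As $r\to0$, $\nabla u^r(\cdot,0)\to A'$ in $L^1(0,T)$ and locally uniformly on $(0,T]$.*

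*Proof.* Rescale by $\varrho(t,x)=\rho(t,rx)$ and $U(t,x)=u(t,rx)/r$. This multiplies the inertial term in (1.1) by $r^2$. Let $(b,v=\nabla^\perp\psi)$ solve (3.1) in physical variables. Then $\nabla^j\psi$ and $\partial_t\nabla^j\psi$ are $O((1+|x|)^{-j})$. With a radial cutoff $\chi$, set

$$
\bar\varrho=\varrho+\omega(b),\qquad\bar U=U+\nabla^\perp\big(\chi(r^{3/4}x)\psi\big).
$$

On the support of the cutoff, $\varrho=1$. On the support of $b$, $U-Ax=O(r)$. So $(\bar\varrho,\bar U)$ solves the rescaled system with an error $O(r)$ in the transport equation, and an error $rf_0+\operatorname{div}g_0$ in the momentum equation. Here $f_0$, $g_0$ and $\partial_tg_0$ are $O(r^{3/4})$ in $H^4$.

Write the exact solution as $(\varrho^r,U^r)=(\bar\varrho+m,\bar U+w)$, and let $D_t=\partial_t+U^r\cdot\nabla$. Then

$$
D_tm=-w\cdot\nabla\bar\varrho+O(r),\qquad r^2\varrho^rD_tw-\operatorname{div}\big(2\mu(\varrho^r)\mathcal M(w)\big)+\nabla q=rf+\operatorname{div}g,
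$$

where

$$
f=-r\varrho^rw\cdot\nabla\bar U-rm(\partial_t\bar U+\bar U\cdot\nabla\bar U)-f_0,\qquad g=2\big(\mu(\varrho^r)-\mu(\bar\varrho)\big)\mathcal M(\bar U)-g_0 .
$$

Let $E=\|m\|_{H^4}^2+\|rw\|_{H^4}^2$, so that $E(0)\le Cr^{3/2}$. While $E\le1$, we have $\|f\|_{H^4}+\|g\|_{H^4}\le C(E^{1/2}+r^{3/4})$. Since $w$ is odd, Poincaré's inequality on the support of $b$ gives

$$
\|w\cdot\nabla\bar\varrho\|_{H^4}\le C\big(\|\nabla w\|_{H^4}+E^{1/2}\big).
$$

Divide the momentum equation by $\varrho^r$ and take the divergence, using $\operatorname{div}D_tw=\operatorname{div}(w\cdot\nabla U^r)$. The resulting elliptic equation for $q$ yields

$$
\|r^2D_tw\|_{H^3}\le C\big(\|\nabla w\|_{H^4}+E^{1/2}+r^{3/4}\big).
$$

Now perform the energy estimate on the derivatives of order at most $4$. The commutators with $\varrho^r$ and $\mu(\varrho^r)$ occur only in orders at least $1$. They contribute at most

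$$
C\big(\|\nabla w\|_{H^4}+E^{1/2}+r^{3/4}\big)\|\nabla w\|_{H^3}.
$$

This is absorbed by interpolation and a large multiple of the estimate of order $0$. For an energy $\tilde E$ equivalent to $E$, we get

$$
\frac d{dt}\tilde E+c\|\nabla w\|_{H^4}^2\le C(\tilde E+r^{3/2}).
$$

Thus the solution exists on $[0,T]$, and $\sup E+\int_0^T\|\nabla w\|_{H^4}^2\,dt\le Cr^{3/2}$. This gives convergence in $L^1(0,T)$.

For uniform convergence, note that $\|w\|_{H^4}\le Cr^{-1/4}$ and $|rU^r|\le C$. Hence $\|\partial_tm\|_{H^2}+\|\partial_tg\|_{L^2}\le Cr^{-1/4}$. Testing with $\partial_tw$ gives

$$
\frac d{dt}\int\big(\mu(\varrho^r)|\mathcal M(w)|^2+g:\nabla w\big)\,dx\le Cr^{-1/4}\big(\|\nabla w\|_{L^2}^2+\|\nabla w\|_{L^2}\big)+Cr^{3/2}.
$$

Integrate from a time in $(0,\tau)$ at which $\|\nabla w\|_{L^2}\le C_\tau r^{3/4}$. We obtain $\|\nabla w(t)\|_{L^2}\le C_\tau r^{1/4}$ for $t\ge\tau$. Therefore

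$$
\|\nabla w(t)\|_{L^\infty}\le C\|\nabla w\|_{L^2}^{2/3}\|\nabla w\|_{H^3}^{1/3}\le C_\tau r^{1/12}.\qquad∎
$$

The map $A\mapsto A'$ is continuous for the convergence in Proposition 5.1, and combs form an open set. So any finite sequence of seeds leading to a comb can be realized by a smooth solution of (1.1). We choose the scales one after another, each so small that the remaining seeds still lead to a comb. The supports can be taken disjoint and arbitrarily close to the origin.

### 5.2 The first comb

**Lemma 5.1.** *Let $u_0$ be as in Theorem 1.1(ii). For all large $s$, there is a smooth solution with initial velocity $u_0$ whose path on some $[0,T]$, $T\le\varepsilon$, is an $s$-comb. The function $\rho_0-1$ is even, vanishes near $0$, and has arbitrarily small support and $L^\infty$ norm.*

*Proof.* Start with $\rho\equiv1$. Since $S(0)\ne0$, on a short interval and in a suitable chart the curve satisfies (P$_\theta$) with $\tau=0$, for some $\theta>0$.

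Use the seeds $\delta h_W(X_1/X_2)\chi(X_2)$, where $\chi$ is even, supported away from $0$, and $\int\chi\,dX_2/|X_2|=1$. By Lemma 3.1 and (3.4), each gives

$$
J=I+Q_b(z)-Q_b(z(0))+O(\delta^2).
$$

The constant term is a change of chart. So, by (3.5), taking $W$ large and then $\delta$ small realizes the flows of Lemma 4.2 on the whole curve, with any accuracy and at finite cost.

Choose the real constant in that lemma so that, after the first flow, $z(0)$ lies on a wall between two cells. It then ends within distance $C\log s$ of $i$, and (C1) holds. Proposition 5.1 finishes the proof. ∎

For part (i) of the theorem, the first comb must be produced by the velocity alone.

**Lemma 5.2.** *For all large $s$, there is a smooth solution with $\rho\equiv1$ and odd $u_0\in H^\infty\cap L^1$ whose path on some $[0,T]$, $T\le\varepsilon$, is an $s$-comb.*

*Proof.* Work in the space of continuous symmetric trace free matrix functions on $[0,1]$, with the uniform norm. Let $\mathcal O$ be the open set of nowhere vanishing paths with injective curve. The homotopy $\theta A(\theta t)$ deforms each of them to a nearly constant path, so $\mathcal O$ is connected. It contains an $s$-comb, namely the image of a vertical segment under the flows used in Lemma 5.1.

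Let $\mathcal A$ be the closure of the set of paths $\nabla u(\cdot,0)$, where $u$ is an odd solution of the Euler equations with $u_0\in H^\infty\cap L^1$ and with vorticity vanishing near $0$. A solution of small amplitude shows that $\mathcal A\cap\mathcal O\ne\emptyset$. We claim that $\mathcal O\subset\mathcal A$.

Let $\zeta\in C_c^\infty(\mathbb R^2\setminus\{0\})$ be even with mean zero. Let $v$ solve

$$
\partial_tv+(Ax+v)\cdot\nabla v+Av+\nabla q=0,\qquad\operatorname{div}v=0,\qquad\operatorname{curl}v|_{t=0}=\delta\zeta .
$$

Then $v=O(|x|^{-3})$. If $A$ comes from an Euler solution $u$, then $u(t,rx)/r+v$ solves the Euler equations up to $O(r)$ in $H^4$. The usual energy estimate shows that $A+\nabla v(\cdot,0)\in\mathcal A$. By continuity, this is true for all $A\in\mathcal A$.

Identify symmetric trace free matrices with complex numbers. By the Biot-Savart law and (2.3), $\nabla v(t,0)$ equals $\delta H_\zeta(z(t))$ times a nowhere vanishing factor, up to $O(\delta^2)$. The mean zero condition is no restriction, since $\zeta-4\zeta(2\,\cdot)$ has transform $-3H_\zeta$.

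If $A\in\mathcal O$, the functions $H_\zeta$ are dense among the continuous functions on its curve. Indeed, suppose that a complex measure $\nu$ on the curve satisfies $\operatorname{Re}\int H_\zeta\,d\nu=0$ for all $\zeta$. Then $G(w)=\int(w-z)^{-2}d\nu(z)$ has zero real part on $\mathbb R$. So $G$ vanishes in the lower half plane, and hence on the connected complement of the curve. The Cauchy transform of $\nu$ thus vanishes almost everywhere, and $\nu=0$.

Now let $A_*$ be close to a point of $\mathcal A\cap\mathcal O$. Ekeland's principle [13] gives $A\in\mathcal A\cap\mathcal O$ such that

$$
\|A''-A_*\|\ge\|A-A_*\|-\tfrac12\|A''-A\|\qquad\text{for all }A''\in\mathcal A .
$$

If $A\ne A_*$, choose $\zeta$ whose first order effect approximates $A_*-A$. This contradicts the inequality for small $\delta$. So $\mathcal A\cap\mathcal O$ is open and closed in $\mathcal O$, and the claim follows.

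Hence the path of some Euler solution $u$ is an $s$-comb. The Navier-Stokes solution with datum $\lambda u_0$ on $[0,1/\lambda]$ is a rescaling of the solution with datum $u_0$ and viscosity $\mu(1)/\lambda$. The latter converges to $u$ in $C([0,1];H^3)$ as $\lambda\to\infty$. It remains to take $\lambda$ large. ∎

### 5.3 Proof of Theorem 1.1

Fix $p_0>2$, take $s_0\ge s(p_0)$ large, and put $s_{k+1}=s_k^{5/4}$. Choose a nonincreasing sequence $p_k\to2$, starting from $p_0$, so slowly that $s_k\ge s(p_k)$.

Begin with the solution of Lemma 5.2 in case (i), or of Lemma 5.1 in case (ii). Propositions 4.3 and 5.1 give, by induction, smooth solutions $(a^k,u^k)$ on intervals $[0,T_k]$, with $T_k\le T_0\le\varepsilon$. They all have initial velocity $u_0$, and the path of $u^k$ is an $s_k$-comb.

The increments $a_0^{k+1}-a_0^k$ are even and smooth, with disjoint supports shrinking to the origin. By scale invariance and the composition estimate,

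$$
\|a_0^{k+1}-a_0^k\|_{\mathcal B_p}\le C_p\,s_k^{-1/7}\qquad\text{whenever }p\ge p_k .
$$

So $a_0^k$ converges in every $\mathcal B_p$, $p>2$, to a function $a_0$ which is smooth away from $0$. For $s_0$ large, $a_0$ has the required support and $L^\infty$ norm. In case (i) we have $a_0^0=0$, and therefore $\|a_0\|_{\mathcal B_{p_0}}\le\varepsilon$.

Let $2<p<4$, and let $T^*$ be the lifespan of the solution with data $(a_0,u_0)$. If $T^*>T_0$, then Lemma 2.1(i) and uniqueness bound $\int_0^{T_k}\|\nabla u^k\|_{L^\infty}dt$ uniformly for large $k$. But this integral is at least half the length of an $s_k$-comb, so it is at least $s_k/4\to\infty$. Hence $T^*\le T_0\le\varepsilon$, and Lemma 2.1(ii) gives the divergence of $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt$. ∎
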